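\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Out}{\mathit{Out}}
\newcommand{\head}{\mathit{head}}
\newcommand{\Commit}{\textsc{Commit}}
\newcommand{\Guess}{\textsc{Guess}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\topic}[1]{\par\smallskip\noindent\emph{#1}\ }

\title{Faster Algorithms for Bounded Connectivity in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of edge-disjoint paths between two vertices determines how many failures their connection survives. We consider the bounded single-source problem in directed graphs: given a source and a constant $k$, compute this number for every vertex, or report that it exceeds $k$. Linear-time algorithms are known for $k\le 2$, and near-linear ones for acyclic graphs. For $k\geq 3$ and general graphs with $n$ vertices and $m$ edges, the best previous bounds we know are $\O(m\cdot n)$ and $\widetilde{\O}(n^\omega)$, where $\omega$ is the matrix multiplication exponent. Both are at least quadratic on sparse graphs. We present a Monte Carlo algorithm with expected running time $\O(m\cdot\log^3 m)$ for every fixed $k$. It also handles vertex-disjoint paths, and it solves the bounded all-pairs problem in $\O(m\cdot n\cdot\log^3 m)$ expected time. The algorithm adapts the search with a doubling cap that Chatterjee, Henzinger and Svozil used for mean-payoff parity games.
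\end{abstract}

\section{Introduction}

\topic{Connectivity in directed graphs.}
For distinct vertices $u$ and $v$, let $\lambda(u,v)$ be the maximum number of edge-disjoint paths from $u$ to $v$. By Menger's theorem, this is also the least number of edges whose deletion leaves no such path. Directed graphs have no analogue of the Gomory--Hu tree, and it is difficult to compute many of these values faster than one at a time.

\topic{Bounded connectivity.}
Questions about fault tolerance usually concern a small number $k$ of failures. The \emph{bounded} connectivity of $(u,v)$ is $\min\{\lambda(u,v),k+1\}$. For one pair it can be computed by $k+1$ graph searches.

\topic{Single-source and all-pairs problems.}
The \emph{single-source} problem asks for the bounded connectivity from a given vertex to every other vertex. The \emph{all-pairs} problem asks for it for every pair. The first problem is reachability for $k=0$ and a question about dominators for $k=1$. We ask whether it can be solved in near-linear time for every fixed $k$.

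\topic{Previous results.}
The single-source problem takes linear time for $k=1$~\cite{AHLT}. The same holds for $k=2$, by the algorithm of Georgiadis, Italiano and Kosinas for $3$-edge-connected components~\cite{GIK}. On acyclic graphs, network coding gives near-linear time for every fixed $k$~\cite{CLL}. Gabow's algorithm~\cite{Gabow} decides in near-linear time whether \emph{all} vertices have connectivity above $k$, but it does not classify the vertices when some do not.

For general graphs and $k\ge3$, we know of no better bounds than $\O(m\cdot n)$, from treating each vertex separately, and $\widetilde\O(n^\omega)$, from the all-pairs algorithm of Akmal and Jin~\cite{AJ}. Even the weaker \emph{rooted terminal} problem, which asks whether some vertex of a given set has connectivity at most $k$, has remained quadratic. De\'ak and Madarasi~\cite[Table~2]{DM} list $\O(n^2)$ as its best known bound for $k\geq3$ on graphs with $\O(n)$ edges. For the all-pairs problem, Abboud et al.~\cite{AGI} obtained $\O(m\cdot n)$ time for every fixed $k$, but only on acyclic graphs.

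\topic{Contributions.}
We answer the question positively, with a randomized algorithm. Table~\ref{tab} compares the bounds.
\begin{enumerate}
\item \emph{Single-source problem.} We give an algorithm with expected running time $2^{\O(k^2\log k)}\cdot m\cdot\log^3 m$ that is correct with high probability. For every vertex of connectivity at most $k$ it also returns a minimum cut. In particular, the rooted terminal problem takes near-linear time for every fixed $k$.
\item \emph{All-pairs problem.} We obtain $\O(m\cdot n\cdot\log^3m)$ expected time for every fixed $k$. For $m=\O(n)$ this is within logarithmic factors of the output size.
\item \emph{Set queries.} After the single-source computation, the bounded connectivity between the source and any vertex set $S$ can be found in $\O(|S|)$ time.
\end{enumerate}

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|}
\hline
 & Previous & This paper\\ \hline
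single-source & $\O(m\cdot n)$, \ $\widetilde\O(n^\omega)$ & $\O(m\cdot\log^3m)$\\ \hline
all-pairs & $\O(m\cdot n^2)$, \ $\widetilde\O(n^\omega)$ & $\O(m\cdot n\cdot\log^3m)$\\ \hline
\end{tabular}
\caption{Bounded edge or vertex connectivity in general directed graphs, for fixed $k\ge3$.}\label{tab}
\end{table}

\topic{Technical contributions.}
Our starting point is an idea of Chatterjee, Henzinger and Svozil~\cite{CHS}. They cap a progress measure and double the cap until a winning set appears. The time is then proportional to the size of that set, and removing the set pays for the search. They also keep a monotone certificate between calls instead of recomputing it. Two things are different for cuts: a set with a small cut cannot be removed, and almost every search may be unsuccessful. We proceed as follows.
\begin{enumerate}
\item We store a constant number of cuts at each vertex, so that a useful cut is never lost once it has been found (Section~\ref{sec:store}).
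\item We give a capped search whose cost depends only on the number of vertices that do \emph{not yet} store the relevant part of the cut being sought (Section~\ref{sec:search}).
\item We double the cap only with probability $1/2$, so that even a hopeless search has logarithmic expected cost. A potential argument shows that $\O(\log^2m)$ rounds still find all the cuts we need (Section~\ref{sec:main}).
\end{enumerate}

\topic{Related works.}
The cuts we store are the important cuts of Marx~\cite{Marx}. Our slots follow the usual branching procedure for them~\cite{Marx,ChenLiuLu}, and Abboud et al.~\cite{AGI} propagate such cuts along a topological order. Searching for a small cut by reversing paths is due to Chechik et al.~\cite{CHILP}, and the random choice of the endpoint to Forster et al.~\cite{FNSYY}. Moving from one minimum cut to the next in a residual graph goes back to Picard and Queyranne~\cite{PQ}. Our potential argument is similar in spirit to Fineman's analysis of random pivots~\cite{Fineman}. The proofs below use none of these results as a black box.

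\section{Preliminaries}

\topic{Graphs.}
Let $G=(V,E)$ be a directed graph, possibly with parallel edges. We assume $m\ge n\geq 2$ and $k\ge2$. The set of edges with tail $v$ is $\Out(v)$. For $X\subseteq V$, let $\partial_GX$ be the set of edges from $X$ to $V\setminus X$, and let $d_G(X)=|\partial_GX|$. The function $d_G$ is submodular. After reversing all edges, we may consider connectivity \emph{to} a fixed sink $t$.

\topic{Normal form.}
Delete all loops and all edges leaving $t$. Replace each vertex $v$ with outgoing edges $e_1,\dots,e_r$, where $r\ge2$, by a chain $v=v_1,\dots,v_r$. The edge $e_i$ leaves $v_i$, and $k+1$ parallel edges lead from $v_i$ to $v_{i+1}$. Deleting $k$ edges cannot break a chain, so bounded connectivities and minimum cuts of size at most $k$ are preserved. From now on $G$ has $N$ vertices, where $n\le N\le n+m$, and out-degree at most $k+2$.

\topic{Cuts.}
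For $Z\subseteq E$, let $C(Z)$ be the set of vertices that cannot reach $t$ in $G-Z$. Let $R(v,Z)$ be the set of vertices reachable from $v$ in $G-Z$. We call $Z$ a \emph{cut of $v$} if $v\in C(Z)$. In that case $R(v,Z)\subseteq C(Z)$.

\topic{Covers.}
The set $Z$ \emph{covers} an edge $e$ if $e\in Z$ or $\head(e)\in C(Z)$. Equivalently, every walk that starts with $e$ and ends in $t$ meets $Z$. The set $Z$ covers $B\subseteq E$ if it covers every edge of $B$, and then $C(B)\subseteq C(Z)$. Covering is transitive. The cuts of a vertex $v\ne t$ are exactly the covers of $\Out(v)$. A \emph{minimum cover} is a cover with the fewest edges.

\topic{Final sets and important cuts.}
A set $Z\subseteq E$ is \emph{final} if its only cover with at most $|Z|$ edges is $Z$ itself. An \emph{important cut of $v$} is an inclusion-minimal cut of $v$ that is final. For final $Z$ and $v\in C(Z)$, let $Z_v$ be the set of edges of $Z$ whose tail lies in $R(v,Z)$. The next lemma collects standard facts in the form we need.

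\begin{lemma}\label{lem:basic}
Let $B\subseteq E$, and let $Z$ be final.
\begin{enumerate}
\item[(a)] Every subset of $Z$ is final, and no edge of $Z$ has its head in $C(Z)$.
\item[(b)] If $v\in C(Z)$, then $Z_v$ is an important cut of $v$, and every cut of $v$ contained in $Z$ contains $Z_v$.
\item[(c)] If $Z$ covers $B$ and $v\in C(B)$, then $R(v,B)\subseteq R(v,Z)$.
\item[(d)] If $Z$ covers $B$, then $Z$ covers every minimum cover of $B$.
\item[(e)] $B$ has a minimum cover that is final.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y$ cover $Z'\subseteq Z$ with $|Y|\le|Z'|$. Then $Y\cup(Z\setminus Z')$ covers $Z$ and has at most $|Z|$ edges. It therefore equals $Z$, which gives $Y=Z'$. Now let $z\in Z$. No simple path starting at $\head(z)$ uses $z$. So if $\head(z)\in C(Z)$, then $Z\setminus\{z\}$ covers $Z$, a contradiction.

(b) On any path from $v$ to $t$, the first edge of $Z$ lies in $Z_v$. Hence $Z_v$ is a cut of $v$, and it is final by~(a). For $z\in Z_v$, the head of $z$ reaches $t$ in $G-Z$ by~(a). Thus $Z\setminus\{z\}$ is not a cut of $v$.

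(c) A path from $v$ in $G-B$ stays in $C(B)\subseteq C(Z)$. By~(a) it uses no edge of $Z$.

(d) For $X\subseteq V\setminus\{t\}$, let $\Gamma(X)$ consist of the edges whose head is outside $X$ and which belong to $B$ or have their tail in $X$. Each edge contributes a submodular term to $|\Gamma(X)|$. Since $X\subseteq C(\Gamma(X))$, the set $\Gamma(X)$ covers $B$ and every $\Gamma(X')$ with $X'\subseteq X$. If $Y$ covers $B$, then $\Gamma(C(Y))\subseteq Y$, with equality when $Y$ is a minimum cover.

Let $Y$ be a minimum cover of $B$, and put $X=C(Z)$ and $X'=C(Y)$. We have $|\Gamma(X\cap X')|\ge|Y|=|\Gamma(X')|$, so submodularity gives $|\Gamma(X\cup X')|\le|\Gamma(X)|$. The set $\Gamma(X)\subseteq Z$ is final by~(a), and $\Gamma(X\cup X')$ covers it. Hence the two sets are equal, and $Z$ covers $\Gamma(X')=Y$.

(e) Choose a minimum cover $Y$ of $B$ with $C(Y)$ inclusion-maximal. Suppose $Y'$ covers $Y$ and $|Y'|\le|Y|$. Then $Y'$ is a minimum cover of $B$ with $C(Y')\supseteq C(Y)$. So $C(Y')=C(Y)$, and $Y'=\Gamma(C(Y'))=Y$.
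\end{proof}

\topic{Relevant parameters.}
We put $K=3\cdot k!$. The notation $\O_k(\cdot)$ hides factors polynomial in $k$ and $K$.

\section{Monotone Storage of Cuts}\label{sec:store}

In this section we describe how the vertices remember the cuts that have been found. The algorithm works in phases $j=0,1,\dots,k$, and phase $j$ looks for important cuts with exactly $j$ edges. Phase $j$ \emph{succeeds} if, at its end, every vertex stores all its important cuts of that size.

\begin{remark}
A set with few outgoing edges cannot simply be contracted. Let $x_1$ and $x_2$ each have one edge to $t$, and let $v$ have two edges to $x_1$. Contracting $\{x_1,x_2\}$ raises $\lambda(v,t)$ from $1$ to $2$. We therefore leave the graph unchanged and record cuts at its vertices.
\end{remark}

\topic{Key idea.}
A local search cannot tell whether the cut it has found is final, and we cannot afford to keep every cut it finds. We reserve a slot for each important cut before knowing that cut. A slot is overwritten only by a cover of its content. In this way its content moves monotonically towards the important cut, and stays there once it arrives.

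\topic{Slots.}
Every vertex $u\ne t$ owns \emph{slots}, each of which holds a set of edges. Some slots are \emph{confirmed}, and their contents are the \emph{stored cuts} of $u$. A vertex is \emph{blocked by} $Y\subseteq E$ if one of its stored cuts is a subset of $Y$.

In phase $0$, one backward search from $t$ finds $C(\emptyset)$. Each vertex of this set gets a confirmed slot holding $\emptyset$. At the start of phase $j\ge1$, each vertex $u\neq t$ gets new unconfirmed slots with the following contents:
\begin{enumerate}
\item the set $\Out(u)$;
\item the set $(A\setminus\{a\})\cup\Out(\head(a))$, for each stored cut $A$ of $u$ and each $a\in A$ with $\head(a)\ne t$.
\end{enumerate}
At the end of the phase, the unconfirmed slots are dropped and the others are frozen.

\topic{The commit operation.}
During phase $j$, slots change only through $\Commit(w,Y,s)$, where $w$ is a vertex, $|Y|=j$, and $s\geq1$ is a cap.
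\begin{enumerate}
\item If $w$ is blocked by $Y$, stop. Otherwise explore $G-Y$ from $w$, without entering vertices blocked by $Y$. Abort if $t$ is reached or more than $s$ vertices are found. Let $P$ be the set of vertices found.
\item Call a vertex \emph{safe} if it lies in $P$ or is blocked by $Y$. Consider each phase-$j$ slot of each $u\in P$. If every edge in the slot belongs to $Y$ or has a safe head, overwrite the slot with $Y$ and confirm it.
\end{enumerate}

\topic{Correctness.}
Every stored cut of $u$ is a cut of $u$, by induction over the commits. Indeed, a vertex blocked by $Y$ lies in $C(Y)$, and a path in $G-Y$ can leave $P$ only through such a vertex. So all safe vertices lie in $C(Y)$. This also shows that a slot is only ever overwritten by a cover of its content.

Let $Z$ be an important cut of $u$. Call $B\subseteq E$ a \emph{lead for $(u,Z)$} if $Z$ is a minimum cover of $B$ and all edges of $B$ have their tails in $R(u,Z)$.

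\begin{lemma}\label{lem:lead}
Suppose that the phases before $j\geq1$ succeeded, and let $Z$ be an important cut of $u$ with $j$ edges. Then some phase-$j$ slot of $u$ holds a lead for $(u,Z)$ throughout the phase. Once this slot holds $Z$, it keeps $Z$.
\end{lemma}

\begin{proof}
\emph{Initial content.} Let $\mathcal A$ be the family of important cuts of $u$ that have fewer than $j$ edges and are covered by $Z$. All of them are stored at $u$. If $\mathcal A$ is empty, let $B=\Out(u)$. Otherwise take a largest $A\in\mathcal A$. Since $Z$ is an inclusion-minimal cut of $u$, there is an edge $a\in A\setminus Z$. Its head lies in $C(Z)$, so it differs from $t$. Let $B=(A\setminus\{a\})\cup\Out(\head(a))$. In both cases $B$ is the initial content of a slot, and $Z$ covers $B$.

Let $Y$ be any final cover of $B$. We claim that $Y$ is a cut of $u$, that the tails of $B$ lie in $R(u,Y)$, and, in the second case, that $|Y|>|A|$. The first case is immediate. In the second case $\head(a)\in C(Y)$, so $Y$ covers $A$ and is a cut of $u$. Lemma~\ref{lem:basic}(a) gives $a\notin Y$. Thus $Y\ne A$, and $|Y|>|A|$ because $A$ is final. By Lemma~\ref{lem:basic}(b) and~(c), the tails of $A$ lie in $R(u,A)\subseteq R(u,Y)$. As $a\notin Y$, so does $\head(a)$. This proves the claim.

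Taking $Y=Z$ shows that the tails of $B$ lie in $R(u,Z)$. Now take a final minimum cover $Y$ of $B$, which exists by Lemma~\ref{lem:basic}(e). Since the tails of $B$ lie in $R(u,Y)$, the subset $Y_u$ already covers $B$. Hence $Y=Y_u$ is an important cut of $u$. By Lemma~\ref{lem:basic}(d), $Z$ covers $Y$. If $|Y|<j$, then $Y\in\mathcal A$, which contradicts either $\mathcal A=\emptyset$ or the choice of $A$. So $|Y|=j$, and $B$ is a lead.

\emph{Overwriting.} Suppose a lead $B$ is overwritten by $Y$. Then $Y$ covers $B$ and has $j$ edges, so it is a minimum cover of $B$. By Lemma~\ref{lem:basic}(d), $Z$ covers $Y$. Every cover of $Y$ covers $B$, so $Z$ is a minimum cover of $Y$.

Consider a walk that starts with an edge of $B$ and ends in $t$, and let $y$ be its first edge in $Y$. All earlier edges have their heads in $C(Y)\subseteq C(Z)$, so none of them belongs to $Z$. Hence the tail of $y$ lies in $R(u,Z)$. The edges of $Y$ with tail in $R(u,Z)$ therefore cover $B$, and by minimality they are all of $Y$. Thus $Y$ is a lead. If $B=Z$, then $Y=Z$ because $Z$ is final.
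\end{proof}

\begin{lemma}\label{lem:closed}
Suppose that the phases before $j\geq1$ succeeded, and let $Z$ be final with $|Z|=j$. The following hold during phase $j$.
\begin{enumerate}
\item[(a)] The set of vertices blocked by $Z$ never shrinks. Whenever it contains $x$, it contains $R(x,Z)$.
\item[(b)] If $w\in C(Z)$ is not blocked by $Z$, then $Z$ is an important cut of $w$.
\item[(c)] If $w\in C(Z)$ and at most $s$ vertices of $R(w,Z)$ are not blocked by $Z$, then $w$ is blocked by $Z$ after $\Commit(w,Z,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $x\in C(Z)$ \emph{light} if $Z_x\ne Z$, and \emph{heavy} otherwise. A light vertex stores $Z_x$ in a frozen slot, so it is always blocked by $Z$. This gives~(b). If $x$ is light and $y\in R(x,Z)$, then $Z_y\subseteq Z_x$, so $y$ is light too. By Lemma~\ref{lem:basic}(b), a heavy vertex is blocked by $Z$ only if it stores $Z$ itself. For each heavy vertex, fix a slot as in Lemma~\ref{lem:lead}.

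We prove~(a) by induction over the commits, together with the statement that every blocked heavy vertex stores $Z$ in its fixed slot. Initially the blocked vertices are exactly the light ones. A commit with $Y\ne Z$ blocks no new vertex by $Z$, because $|Y|=|Z|$. It unblocks none, by Lemma~\ref{lem:lead}.

Consider a commit with $Y=Z$ that reaches step~2, and let $u\in P$. Then $u$ is heavy. A path from $u$ in $G-Z$ stays in $P$ until it enters a blocked vertex, and by induction it stays among blocked vertices afterwards. Hence all of $R(u,Z)$ is safe. The fixed slot of $u$ holds a lead, so each of its edges belongs to $Z$ or has its head in $R(u,Z)$. The slot is therefore overwritten with $Z$. After the commit, the blocked vertices are exactly the safe ones, which proves~(a). Under the hypothesis of~(c) the commit does not abort, so~(c) follows.
\end{proof}

\topic{Running time.}
Let $T_j$ be the largest number of slots that a vertex has in phase $j$. Then $T_0\le1$. Cuts stored before phase $j$ have at most $j-1$ edges, so $T_j\le 1+j\cdot T_{j-1}$. Hence $T_k\le e\cdot k!\le K$. Each slot holds $\O(k)$ edges, and testing whether a vertex is blocked takes $\O_k(1)$ time. We have shown the following.

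\begin{theorem}\label{thm:store}
At all times, every vertex stores at most $K$ sets, each of which is a cut of that vertex with at most $k$ edges. Starting a phase takes $\O_k(N)$ time, and $\Commit(w,Y,s)$ takes $\O_k(s)$ time.
\end{theorem}

\section{Capped Search for an Important Cut}\label{sec:search}

In this section we find an important cut $Z$ of a vertex $w$, one edge at a time. The cap only has to exceed the number of vertices of $R(w,Z)$ that are not blocked by $Z$. This number can be far smaller than $|R(w,Z)|$.

\topic{Key idea.}
Suppose there are at most $s$ such vertices, and we explore $2s$ vertices. A random explored vertex is then likely to be blocked by $Z$ or to lie beyond $Z$. In the first case one of its stored cuts reveals an edge of $Z$. In the second case we reverse a path to it, which can happen at most $|Z|$ times.

\topic{Algorithm.}
The procedure $\Guess(w,Y,s)$ receives the set $Y$ of edges guessed so far. Let $H$ be $G-Y$ with all vertices blocked by $Y$ deleted. The graph $H$ is accessed locally and never built. To \emph{sample at} a vertex means to choose one of its stored cuts uniformly at random, and then one edge of that cut uniformly at random.

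The procedure maintains a graph $H'$, obtained from $H$ by reversing paths, a vertex set $Q$, a vertex $y$ and an edge $a$. Initially $H'=H$, $Q=\emptyset$, $y=w$, and $a$ is undefined. It fails if $w$ is not in $H$, if an instruction cannot be carried out, or if step~3 is reached more than $k+1$ times.
\begin{enumerate}
\item Run breadth-first search from $y$ in $H'-Q$. Stop when $t$ is found, when $2s$ vertices have been found, or when the search is exhausted. Let $S$ be the set of vertices found.
\item If $t\notin S$ and $|S|<2s$, add $S$ to $Q$ and continue as follows. If $|Q|\ge2s$, sample at a uniformly random vertex of $Q$ and return the result. If $|Q|<2s$, choose any $a\in\partial_HQ$, set $y=\head(a)$, and go to step~1.
\item Otherwise, let $x=t$ if $t\in S$, and let $x$ be uniformly random in $S$ if not. Do one of the following, each with probability $1/3$:
\begin{enumerate}
\item[(i)] return $a$;
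\item[(ii)] sample at $x$ and return the result;
\item[(iii)] reverse in $H'$ the search path from $y$ to $x$, and go to step~1.
\end{enumerate}
\end{enumerate}
The procedure $\Search(w,s)$ of phase $j$ starts with $Y=\emptyset$ and adds the result of $\Guess(w,Y,s)$ to $Y$, $j$ times in succession. If no call fails and $|Y|=j$, it calls $\Commit(w,Y,s)$.

\topic{Correctness.}
Put $q=6^{-(k+1)}/(kK)$.

\begin{lemma}\label{lem:guess}
Let $Z$ be an important cut of $w$ with $|Z|\le k$, and let $U$ be the set of vertices of $R(w,Z)$ that are not blocked by $Z$. Suppose that $w\in U$, $|U|\le s$ and $Y\subsetneq Z$. Then $\Guess(w,Y,s)$ returns an edge of $Z\setminus Y$ with probability at least $q$.
\end{lemma}

\begin{proof}
Let $D=Z\setminus Y$. The vertex $w$ belongs to $H$. Let $R$ be the set of vertices reachable from $w$ in $H-Z$, so that $R\subseteq R(w,Z)$ and $t\notin R$. A vertex of $R\setminus U$ is blocked by $Z$ but not by $Y$. Sampling at it therefore gives an edge of $D$ with probability at least $1/(kK)$.

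\emph{The cut in $H$.} Every path to $t$ in $G-Y$ lies in $H$. Hence $X\subseteq C(Y\cup\partial_HX)$ for every $X\subseteq V(H)\setminus\{t\}$. In particular, $Y\cup\partial_HR$ is a cut of $w$ contained in $Z$, so $\partial_HR=D$ by minimality. If $X\supseteq R$, then $Y\cup\partial_HX$ covers $Z$. Since $Z$ is final, we obtain
\begin{equation}\label{eq:final}
R\subseteq X\subseteq V(H)\setminus\{t\}\ \text{ and }\ d_H(X)\le|D|\quad\Longrightarrow\quad\partial_HX=D.
\end{equation}
Counting the reversed paths gives, for every vertex set $X$,
\begin{equation}\label{eq:rev}
d_H(X)=d_{H'}(X)+\#\{\text{paths starting in }X\}-\#\{\text{paths ending in }X\}.
\end{equation}

\emph{Good states.} Call the state at the start of step~1 \emph{good} if the following hold:
\begin{itemize}
\item every reversed path starts in $R\cap(Q\cup\{y\})$ and ends outside $R$;
\item $Q\subseteq R$ and $d_{H'}(Q)=0$;
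\item $y\in R$, or $y=\head(a)$ with $a\in D$.
\end{itemize}
The initial state is good. Consider a good state with $i$ reversed paths. Applying~\eqref{eq:rev} to $R$ gives $i\le|D|\le k$.

\emph{Step 2.} Let $Q'=Q\cup S$. Then $t\notin Q'$ and $d_{H'}(Q')=0$. All reversed paths start in $Q'\cap R$, and none ends there. By~\eqref{eq:rev}, $d_H(Q')\le i$ and $d_H(Q'\cap R)=i+d_{H'}(Q'\cap R)$. Submodularity yields
\[
d_H(Q'\cup R)\le|D|-d_{H'}(Q'\cap R).
\]
By~\eqref{eq:final}, $\partial_H(Q'\cup R)=D$, and consequently $d_{H'}(Q'\cap R)=0$. Since $y\in Q'$, the vertex $y$ is not the head of an edge of $D$, so $y\in R$. Every vertex of $S$ is reachable from $y$ in $H'$, and no edge of $H'$ leaves $Q'\cap R$. Hence $Q'\subseteq R$.

If $|Q'|\ge2s$, at least half of $Q'$ lies in $R\setminus U$, and the procedure succeeds with probability at least $1/(2kK)$. Otherwise an edge $a\in\partial_HQ'$ exists, because $w\in Q'$ and $Y$ is not a cut of $w$. Its tail lies in $R$, so either $a\in D$ or $\head(a)\in R$. The new state is good.

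\emph{Step 3.} If $y\notin R$, then option~(i) succeeds. Suppose $y\in R$. With probability at least $1/2$ we have $x\notin U$. If then $x\in R$, option~(ii) succeeds with probability at least $1/(kK)$. If instead $x\notin R$, option~(iii) leads to a good state with $i+1$ reversed paths, since the reversed path avoids $Q$.

Thus, in a good state, step~3 takes a suitable option with probability at least $1/6$. Good states have at most $k$ reversed paths. By downward induction on $i$, the probability of success from a good state with $i$ reversed paths is at least $6^{-(k+1-i)}/(kK)$.
\end{proof}

\topic{Running time.}
The searches that lead to step~2 find fewer than $4s$ vertices in total. There are at most $k+2$ other searches, each finding at most $2s$ vertices. Out-degrees in $H'$ are $\O(k)$. To find $a$, we push the outgoing $H$-edges of a vertex on a stack when it joins $Q$, and pop until we meet an edge whose head is outside $Q$. All marks and reversals are undone at the end. So $\Guess$ takes $\O_k(s)$ time on every input.

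Stored cuts do not change between the guesses of one search. Lemmas~\ref{lem:closed} and~\ref{lem:guess} therefore give the following result, with $p=q^k=2^{-\O(k^2\log k)}$.

\begin{theorem}\label{thm:search}
$\Search(w,s)$ takes $\O_k(s)$ time. Suppose that the phases before $j\geq1$ succeeded, that $Z$ is final with $|Z|=j$, and that $w\in C(Z)$. If at most $s$ vertices of $R(w,Z)$ are not blocked by $Z$, then with probability at least $p$ the vertex $w$ is blocked by $Z$ after the search.
\end{theorem}

\section{Important Cuts for All Vertices}\label{sec:main}

In this section we choose the caps and complete the algorithm.

\topic{Key idea.}
Doubling the cap until the search succeeds, as in~\cite{CHS}, would cost $\Omega(N)$ for every vertex without a small cut. We let a coin decide whether to double. A vertex that needs cap $s$ then receives it with probability about $1/s$. When it succeeds, it blocks about $s$ vertices, and this makes the searches of other vertices cheaper.

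\topic{Algorithm.}
A \emph{turn} of a vertex $w\neq t$ starts with $s=1$ and proceeds as follows.
\begin{enumerate}
\item Call $\Search(w,s)$.
\item If $s\ge N$, end the turn. Otherwise toss a fair coin. On tails, end the turn. On heads, double $s$ and go to step~1.
\end{enumerate}
In a \emph{round}, every vertex other than $t$ takes $\lceil2/p\rceil$ turns, in any fixed order. After phase $0$, we run phases $1,\dots,k$, each with $\rho$ rounds. The number $\rho$ is fixed below.

\topic{Correctness.}
Suppose that the phases before $j$ succeeded, and fix a final set $Z$ with $j$ edges. Let $O$ be the set of vertices of $C(Z)$ that are not blocked by $Z$. For $w\in O$, let $s(w)=|O\cap R(w,Z)|$, so that $1\le s(w)\le N$. Define
\[
\Phi=\sum_{w\in O}\bigl(1+\ln s(w)\bigr).
\]

\begin{lemma}\label{lem:pot}
Condition on the state at the start of a round, and let $\Phi'$ be the potential at its end. Then
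\[
\mathbb E[\Phi']\le\Bigl(1-\frac1{2(1+\ln N)}\Bigr)\cdot\Phi .
\]
\end{lemma}

\begin{proof}
The symbols $O$ and $s(w)$ refer to the start of the round. Let $O'\subseteq O$ be the corresponding set at its end, and put $s'(w)=|O'\cap R(w,Z)|$ for $w\in O$.

A turn of $w\in O$ reaches a cap of at least $s(w)$ with probability at least $1/(2s(w))$. Blocked vertices stay blocked. So by Theorem~\ref{thm:search}, whatever happened before the turn, $w$ is blocked after it with probability at least $p/(2s(w))$. In that case all of $R(w,Z)$ is blocked, by Lemma~\ref{lem:closed}(a).

For $u\in O$, define
\[
h(u)=\sum_{w\in O\,:\ u\in R(w,Z)}\frac1{s(w)} .
\]
The vertex $u$ can remain in $O'$ only if every $w$ in this sum is unblocked after each of its turns. Multiplying the conditional probabilities gives $\Pr[u\in O']\le e^{-h(u)}$. Exchanging the order of summation and using $xe^{-x}\le1/e$, we get
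\[
\mathbb E\Bigl[\sum_{w\in O}\frac{s'(w)}{s(w)}\Bigr]
=\mathbb E\Bigl[\sum_{u\in O'}h(u)\Bigr]
\le\sum_{u\in O}h(u)\,e^{-h(u)}\le\frac{|O|}{e}.
\]
If $w\in O'$, its term in the potential drops by $\ln(s(w)/s'(w))\ge1-s'(w)/s(w)$. If $w\in O\setminus O'$, then $s'(w)=0$ and its term drops by at least $1$. Hence
\[
\mathbb E[\Phi-\Phi']\ge\Bigl(1-\frac1e\Bigr)|O|\ge\frac{|O|}2\ge\frac{\Phi}{2(1+\ln N)}.\qedhere
\]
\end{proof}

Initially $\Phi\le N(1+\ln N)$, and $\Phi\ge1$ as long as $O\ne\emptyset$. By Markov's inequality, after $\rho$ rounds
\[
\Pr[O\ne\emptyset]\le N(1+\ln N)\cdot\exp\Bigl(-\frac{\rho}{2(1+\ln N)}\Bigr).
\]
If $O=\emptyset$, then every vertex that has $Z$ as an important cut is blocked by $Z$. By minimality of $Z$, that vertex stores $Z$.

Over all phases there are at most $k\cdot((k+2)N)^k$ sets $Z$. Fix a constant $c$. A union bound shows that, for a suitable $\rho=\O(k\log k\cdot\log^2N)$, the probability that some phase is the first to fail is at most $N^{-c}$.

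\topic{Running time.}
A turn uses the cap $2^i$ with probability $2^{-i}$, for $0\le i\le\lceil\log_2N\rceil$. Its expected cost is therefore $\O_k(\log N)$, whether or not earlier phases succeeded. There are at most $k\cdot\rho\cdot\lceil2/p\rceil\cdot N$ turns. This proves our main result.

\begin{theorem}\label{thm:main}
Let $G$ be in normal form, and let $c$ be a constant. In expected time $2^{\O(k^2\log k)}\cdot N\cdot\log^3N$ one can compute, for every vertex $v\neq t$, a list of at most $3\cdot k!$ cuts of $v$, each with at most $k$ edges. With probability at least $1-N^{-c}$, every list contains all important cuts of its vertex that have at most $k$ edges.
\end{theorem}

\section{Bounded Connectivity Values}

In this section we derive the bounds stated in the introduction. Assume that all phases succeeded.

\topic{Single vertices and sets.}
For $S\subseteq V\setminus\{t\}$, let $\lambda(S,t)$ be the least size of an edge set that is a cut of every vertex of $S$. Such sets are exactly the covers of $\bigcup_{v\in S}\Out(v)$. By Lemma~\ref{lem:basic}(e), one of minimum size is final; call it $Z$. If $|Z|\le k$, then every $v\in S$ stores $Z_v\subseteq Z$, by Lemma~\ref{lem:basic}(b).

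For $S=\{v\}$, it follows that a smallest stored cut of $v$ is a minimum cut. Moreover, the list of $v$ is empty exactly when $\lambda(v,t)>k$.

For general $S$, start with $Y=\emptyset$. If all of $S$ is blocked by $Y$, report $Y$. Otherwise pick a vertex $v\in S$ that is not blocked by $Y$, and branch to $Y\cup A$ for each stored cut $A$ of $v$. Discard branches with more than $k$ edges. Every step adds an edge, so the search tree has depth at most $k$ and degree at most $K$.

Every reported set is a cut of all vertices of $S$. If $|Z|\le k$, the branch that always chooses $Z_v$ reports a subset of $Z$. Hence a smallest reported set has size $\lambda(S,t)$, and nothing is reported if $\lambda(S,t)>k$.

\topic{Vertex-disjoint paths.}
Before passing to the normal form, split every $x\ne t$ into $x^-$ and $x^+$, joined by one edge $(x^-,x^+)$. Replace each edge $(x,y)$ with $x\neq t$ by $(x^+,y^-)$, where $t^-=t$. The maximum number of internally vertex-disjoint paths from $v$ to $t$ is then $\lambda(v^+,t)$.

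\topic{All pairs.}
Apply Theorem~\ref{thm:main} once for each choice of $t$, with $c$ increased by one.

\begin{theorem}
Fix $k$ and $c$, and let $G$ be a directed graph with $n$ vertices and $m\geq n$ edges. The following can be done with error probability at most $n^{-c}$.
\begin{enumerate}
\item The bounded single-source problem, for edge or vertex connectivity, can be solved in $\O(m\cdot\log^3m)$ expected time.
\item The bounded all-pairs problem, for edge or vertex connectivity, can be solved in $\O(m\cdot n\cdot\log^3m)$ expected time.
\item For a given sink $t$, after $\O(m\cdot\log^3m)$ expected preprocessing time, $\min\{\lambda(S,t),k+1\}$ can be computed for any $S\subseteq V\setminus\{t\}$ in $\O(|S|)$ time.
\end{enumerate}
The error is one-sided: every reported cut is a cut, so no connectivity is ever underestimated.
\end{theorem}

\section{Conclusion}

We have shown that bounded single-source connectivity in directed graphs can be computed in near-linear time for every fixed bound. The algorithm combines a search with a doubling cap and a store of cuts that only improves, so that each successful search makes later ones cheaper. It is randomized, and its dependence on $k$ is exponential. We leave open whether either feature can be avoided. Two runs of the algorithm, on $G$ and on its reverse, give the $k$-edge-connected component of any one vertex. A further question is whether all these components can be computed together in near-linear time.

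\end{document}
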